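\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Full Domination for Typical Matrix Cocycles\\ over Interval Exchange Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{defn}{Definition}

\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\maketitle
\setlength{\parindent}{0pt}
\setlength{\parskip}{5pt}

\begin{abstract}
\noindent
Attach a real or complex $d\times d$ matrix to each interval of an interval exchange transformation, and multiply these matrices along orbits. We prove that for almost every interval exchange and almost every choice of matrices, all consecutive singular values of the products separate at a uniform exponential rate. Hence the Lyapunov spectrum is simple, and the cocycle is cohomologous to a piecewise constant diagonal one.

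\noindent
This is a counterpart for interval exchanges of the theorems of Furstenberg and Goldsheid--Margulis on random matrices. It implies that the typical extension with fibre $\SL(d,\R)/\SL(d,\mathbb Z)$ is ergodic, which answers a question of Scheglov. The proof controls the nonabelian Rauzy--Veech renormalization at infinity by means of total positivity.
\end{abstract}

\section{Introduction}

\subsection{\textit{The results and aim of the paper}}

Scheglov \cite{S} extended Rauzy--Veech induction to piecewise constant cocycles with values in a Lie group, and applied it to compact groups. His argument needs a finite Haar measure, and he asked what happens for noncompact groups. The aim of this paper is to determine the typical behaviour for the general and special linear groups, real and complex, in every dimension.

Let $T=(\lambda,\pi)$ be an interval exchange transformation (IET) of $I=[0,1)$, with $n\ge2$ intervals $I_\alpha$ and an irreducible permutation $\pi$. Let $\K$ be $\R$ or $\C$. A tuple $g=(g_\alpha)\in\GL(d,\K)^n$ defines a \emph{simple cocycle}
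\[
\phi_g(x)=g_\alpha\ \text{ for }x\in I_\alpha,\qquad
\phi_g^m(x)=\phi_g(T^{m-1}x)\cdots\phi_g(Tx)\phi_g(x).
\]
Write $s_1\ge\dots\ge s_d$ for the singular values of a matrix. We call $g$ \emph{$k$-dominated} over $T$ if there are $C,c>0$ such that
\begin{equation}\label{dom}
\frac{s_{k+1}(\phi_g^m(x))}{s_k(\phi_g^m(x))}\le Ce^{-cm}\qquad\text{for all }x\in I,\ m\ge1.
\end{equation}
We call $g$ \emph{fully dominated} if this holds for every $1\le k<d$.

\begin{Theorem}[Full domination]\label{main}
Let $\pi$ be irreducible, let $d\ge2$, and let $G$ be $\GL(d,\K)$ or $\SL(d,\K)$. For Lebesgue almost every $\lambda$, the tuples that are fully dominated over $T=(\lambda,\pi)$ form an open subset of $G^n$ of full Haar measure. In particular, the typical simple cocycle has $d$ distinct Lyapunov exponents.
\end{Theorem}

The base has zero entropy, and the cocycle ranges over a finite-dimensional space. Still, the conclusion is uniform in $x$, which is more than holds for typical independent random matrices. Some tuples must be excluded, for instance the unitary ones.

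Full domination gives a normal form, which reduces the typical nonabelian cocycle to abelian ones.

\begin{Theorem}[Diagonal form]\label{diag}
Let $T$ satisfy Keane's condition and let $g\in\GL(d,\K)^n$ be fully dominated. There are a tuple $\tilde g$ of diagonal matrices and a function $H:I\to\GL(d,\K)$, with $H$ and $H^{-1}$ of bounded variation, such that
\[
\phi_g(x)H(x)=H(Tx)\phi_{\tilde g}(x)\qquad\text{for all }x\in I.
\]
Locally, $g\mapsto\tilde g$ can be chosen to be a real analytic submersion onto an open set of diagonal tuples.
\end{Theorem}

The next two theorems answer the question posed in Problem 3 of \cite{S}, and Problem 4 of \cite{S} for the groups considered here.

\begin{Theorem}[Homogeneous extensions]\label{homog}
Let $G=\SL(d,\K)$, $d\ge2$. For almost every $(\lambda,g)$ and every lattice $\Gamma\subset G$, the map $T_g(x,y)=(Tx,\phi_g(x)y)$ of $I\times G/\Gamma$ is ergodic. It is mixing on the orthogonal complement of the functions of $x$, and it is weakly mixing if $\pi$ is not a rotation.
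\end{Theorem}

\begin{Theorem}[Cohomological non-equivalence]\label{cohom}
Let $G$ be as in Theorem~\ref{main}. For almost every $\lambda$ and every $h\in G^n$, the set of $g\in G^n$ for which $\phi_g$ is measurably cohomologous to $\phi_h$ has Haar measure zero.
\end{Theorem}

We outline the proof of Theorem~\ref{main}. Renormalization preserves an infinite volume on the space of conjugacy classes of tuples. From some classes, a short sequence of Rauzy steps leads to a ping-pong tuple, and then \eqref{dom} holds for some $k$. The central point is that the remaining classes have \emph{finite} volume (Theorem~\ref{finite}). In the coordinates of Fock and Goncharov the volume is the logarithmic volume of an algebraic torus. So, outside a set of finite volume, the sizes of all relevant minors are given by piecewise linear functions of the logarithms of the coordinates. Total positivity shows that this piecewise linear model has no bad direction. This produces one gap. We then split the cocycle into two smaller simple cocycles, which are again typical, and use induction on $d$.

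\subsection{\textit{Overview of the previous results}}

For independent random matrices, positivity of the top exponent is due to Furstenberg \cite{Fu}, and simplicity of the spectrum to Guivarc'h--Raugi \cite{GR} and Goldsheid--Margulis \cite{GM}. Extensions such as \cite{AV,Vi} rely on hyperbolicity of the base.

Without hyperbolicity the main general tool is Kotani theory. For $\SL(2,\R)$, Theorem~\ref{main} is within its reach: one combines Kotani's theorem on finitely valued potentials \cite{Ko} with the uniformity theorem of Damanik and Lenz \cite{DL}. See \cite{CDK} for Schr\"odinger operators over IETs. Avila \cite{Av} and Xu \cite{Xu} proved density of positive exponents over arbitrary aperiodic bases, in infinite-dimensional spaces of cocycles, for $\SL(2,\R)$ and for symplectic and related groups. As Xu explains, these methods need an action on a Hermitian symmetric space. They do not apply to $\SL(d,\C)$, or to $\SL(d,\R)$ with $d\ge3$. For these groups we know of no earlier result giving even a positive top exponent for typical simple cocycles, for any $n\ge 2$.

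For $n=d=2$ the renormalization is the action of the modular group on Markoff triples, studied by Bowditch \cite{Bo}. Recently Ghazouani and Martin-Baillon \cite{GhM} analysed this case for $\SL(2,\R)$. They asked what the set of simple cocycles with zero exponent looks like over general IETs. Theorem~\ref{main} places this set inside a closed null set, in every dimension.

\subsection{Checklist of notations.}

$\alpha,\beta$: letters naming the $n$ intervals; $\omega,\omega'$: the last letters of the two rows of $\pi$\\
$\delta,\gamma$: paths in the Rauzy diagram; $\RR_\delta$, $B_\delta$: their actions on tuples and on lengths\\
$\tau,\tau'$: the two twist loops; $\delta_*$: a fixed positive loop\\
$\|M\|_j$: the largest absolute value of a $j\times j$ minor of $M$, with $\|M\|_0=1$\\
$\TT=(\C^*)^D$, $D=(n-1)(d^2-1)$: the coordinate torus\\
$\Omega=\bigwedge_i dz_i/z_i$ and $\Log z=(\log|z_i|)_i$: its volume form and logarithm map\\
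$C,c$: positive constants which may change from line to line

\section{Acknowledgements}

Several ideas are borrowed. The renormalization of tuples, and the use of an invariant measure to bound the set of orbits that eventually stay in a given set, come from \cite{S}. The scheme of showing that a definite proportion of parameters escapes at every scale goes back to Kerckhoff \cite{Ke}. Lemma~\ref{pp} is a form of the avalanche principle \cite{GS}. The coordinates and their positivity are due to Fock and Goncharov \cite{FG}, building on Lusztig \cite{Lu}. The product of jumps in Section~\ref{blocks} is a version of the slithering map of Bonahon and Dreyer \cite{BD} and of the abelianization of Gaiotto, Moore and Neitzke \cite{GMN}. Fenyes \cite{Fe} carried it out for uniformly hyperbolic $\SL(2,\C)$ cocycles over IETs. The main new steps are Theorems~\ref{stretch} and~\ref{finite}.

\section{The Extended Rauzy--Veech Renormalization}

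\subsection{\textit{Rauzy paths}}

We record $\pi$ by a top and a bottom row, which list the letters in the order of the intervals before and after the exchange. Let $\alpha$ and $\beta$ be the last letters of the top and bottom rows. Inducing $T$ and the cocycle on $[0,1-\min(\lambda_\alpha,\lambda_\beta))$ has the following effect.

\emph{Top step} ($\lambda_\alpha>\lambda_\beta$). In the bottom row $\beta$ moves to just after $\alpha$, and $g_\beta$ becomes $g_\alpha g_\beta$.

\emph{Bottom step} ($\lambda_\alpha<\lambda_\beta$). In the top row $\alpha$ moves to just after $\beta$, and $g_\alpha$ becomes $g_\alpha g_\beta$.

A finite path $\delta$ of steps thus gives a map $\RR_\delta$ on tuples. It is a bijection preserving Haar measure, and it commutes with simultaneous conjugation. Each entry of $\RR_\delta g$ is a positive word in the entries of $g$. Let $B_\delta$ be the matrix whose column $\alpha$ counts the letters in the word of index $\alpha$. The length vectors whose path begins with $\delta$ form the cone $B_\delta\R^n_+$. We write $\delta\gamma$ for $\delta$ followed by $\gamma$.

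A permutation is \emph{standard} if the last letter of each row is the first letter of the other. The following facts are classical \cite{Ra,Ve,Ma}.

\begin{Theorem}[Rauzy, Veech, Masur]\label{RV}
Every Rauzy class contains a standard permutation, and there is a loop $\delta_*$ at it with $B_{\delta_*}$ positive. For almost every $\lambda$, the map $T$ is ergodic, satisfies Keane's condition, and its path contains every finite path of the diagram infinitely often. Conditionally on an initial path $\gamma$, the normalized induced length vector has density proportional to $\langle q,\cdot\rangle^{-n}$, where $q$ is the vector of column sums of $B_\gamma$.
\end{Theorem}

Until the end of Section~\ref{onegap} we fix a standard $\pi$, and \emph{loop} means a loop at $\pi$. Let $\omega$ and $\omega'$ be the last letters of its top and bottom rows.

\begin{Lemma}\label{dist}
(a) For each loop $\delta$ there is $p(\delta)>0$ with this property: conditionally on any initial path ending with $\delta_*$, the path continues with $\delta$ with probability at least $p(\delta)$.

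(b) For almost every $\lambda$, the cones of the initial paths of $\lambda$ shrink to the ray through $\lambda$. The columns of index $\omega$ of the matrices $B_\delta$, over all loops $\delta$, span $\R^n$.
\end{Lemma}

\begin{proof}
If $\gamma$ ends with $\delta_*$, the ratios of the entries of $q$ are bounded in terms of $B_{\delta_*}$ alone. This gives (a). The matrix $B_{\delta_*}$ strictly contracts Hilbert's projective metric, and the other matrices do not expand it, so the cones shrink. The column of index $\omega$ of $B_\delta$ lies in the closure of the cone of $\delta$. Hence the directions of these columns are dense in $\R^n_+$.
\end{proof}

\subsection{\textit{Ping-pong tuples}}

\begin{defn}
A tuple $h$ is \textbf{ping-pong} if, for some $k$ and some $C,c>0$, every product of $m$ entries of $h$ satisfies $s_{k+1}/s_k\le Ce^{-cm}$.
\end{defn}

This property is Borel. It is unchanged by conjugation and by multiplying the entries by scalars. Suppose that the path of $T$ begins with $\delta$ and that $\RR_\delta g$ is ping-pong. Then $g$ is $k$-dominated over $T$ for some $k$, because every orbit segment consists of return words and two ends of bounded length.

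For a tuple $h$ of invertible matrices over any field with an absolute value, put
\[
\kappa_k(h)=\max_\alpha\frac{\|h_\alpha\|_{k-1}\|h_\alpha\|_{k+1}}{\|h_\alpha\|_k^2},\qquad
\epsilon_k(h)=\min_{\alpha,\beta}\frac{\|h_\alpha h_\beta\|_k}{\|h_\alpha\|_k\|h_\beta\|_k},\qquad
\chi_k(h)=\frac{\epsilon_k(h)^2}{\kappa_k(h)}.
\]
By Lemma~\ref{pp} in the Appendix, there is a constant $C_d$ such that a complex tuple with $\chi_k(h)\ge C_d$ is ping-pong.

\subsection{\textit{Long twists}}

Since $\pi$ is standard, $n-1$ consecutive top steps form a loop $\tau$. It replaces $g_\beta$ by $g_\omega g_\beta$ for every $\beta\ne\omega$. Likewise $n-1$ bottom steps form a loop $\tau'$, which replaces $g_\beta$ by $g_\beta g_{\omega'}$ for every $\beta\neq\omega'$.

\begin{defn}
A tuple $g$ over an algebraically closed field is \textbf{generic} if $g_\omega$ has distinct eigenvalues and, in an eigenbasis of $g_\omega$, all principal minors of the other entries are nonzero.
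\end{defn}

Generic tuples form a nonempty Zariski open set defined over $\mathbb Q$. It is invariant under conjugation and scaling.

\begin{Lemma}\label{twist}
Let $g$ be a generic tuple over an algebraically closed field with an absolute value. Order the eigenvalues of $g_\omega$ so that $|\mu_1|\ge\dots\ge|\mu_d|$. If $|\mu_k|>|\mu_{k+1}|$, then $\chi_k(\RR_{\tau^N\tau'}g)\to\infty$ as $N\to\infty$.
\end{Lemma}

\begin{proof}
A fixed change of basis alters each $\|\cdot\|_j$ by a bounded factor, so we may assume that $a=g_\omega$ is diagonal. Each entry of $\RR_{\tau^N\tau'}g$ is a product of one or two factors $a^Nb$, where $b$ is some $g_\beta$ with $\beta\ne\omega$, or $b=ag_{\omega'}$. Every such $b$ has a nonzero leading $k\times k$ minor.

Let $P$ be the coordinate projection of the $k$-th exterior power onto $e_1\wedge\dots\wedge e_k$. Then
\[
(\mu_1\cdots\mu_k)^{-N}\Lambda^k(a^Nb)\longrightarrow P\,\Lambda^kb .
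\]
The matrix $P\,\Lambda^kb\,P$ is a nonzero multiple of $P$, so any product of these limits is nonzero. Hence a product $M$ of $l\le4$ factors satisfies $\|M\|_k\asymp|\mu_1\cdots\mu_k|^{lN}$. It also satisfies $\|M\|_j\le C|\mu_1\cdots\mu_j|^{lN}$ for all $j$. Therefore $\epsilon_k\ge c$ and $\kappa_k\le C|\mu_{k+1}/\mu_k|^N$.
\end{proof}

\begin{Lemma}\label{ae}
For almost every $g\in\GL(d,\K)^n$ there is a loop $\delta$ such that $\RR_\delta g$ is ping-pong.
\end{Lemma}

\begin{proof}
For almost every $g$, all the tuples $\RR_\delta g$ are generic. By Lemmas~\ref{twist} and~\ref{pp} it suffices to find a loop $\delta$ such that $(\RR_\delta g)_\omega$ has two eigenvalues of different moduli. If $\K=\C$ or $d\ge3$, then $a=g_\omega$ itself has this property for almost every $g$.

Let $\K=\R$ and $d=2$. Outside a null set, the only remaining case is that $a$ is a multiple of an irrational rotation in some basis, and $b=g_{\omega'}$ has singular values $s_1>s_2$ in that basis. The maximum of $\tr(Qb)$ over rotations $Q$ is $s_1+s_2>2\sqrt{\det b}$ if $\det b>0$, and $s_1-s_2>0$ if $\det b<0$. So for some $N$ the matrix $a^{N+1}b=(\RR_{\tau^N\tau'}g)_\omega$ has real eigenvalues of different moduli.
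\end{proof}

\section{The tuples that escape slowly have finite volume}

\subsection{\textit{Fock--Goncharov coordinates}}

Take a $2n$-gon whose boundary consists of an upper and a lower chain, both running from a left vertex to a right vertex. Label the sides of these chains by the two rows of $\pi$. Gluing equally labelled sides and removing the vertices gives a punctured surface, whose fundamental group is free on the letters.

\begin{defn}
A \textbf{framed tuple} is a tuple $g\in\PGL(d,\C)^n$ with a complete flag at each vertex of the polygon, such that $g_\alpha$ takes the flags at the left and right ends of the upper side $\alpha$ to those at the left and right ends of the lower side $\alpha$.
\end{defn}

This is a framed local system on the surface in the sense of \cite{FG}. Any triangulation of the polygon gives an ideal triangulation of the surface. It has no self-folded triangles, since $\pi$ is irreducible.

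Let $\mathcal T$ be the triangulation by the diagonals from the left vertex, and let $e_0$ be the diagonal to the right vertex. A \emph{turn} is an upward passage through a triangle of $\mathcal T$, from one edge to another. Each triangle has two turns. The turns are the arrows of a directed graph whose vertices are the edges of $\mathcal T$. This graph consists of a tree leading from $e_0$ to the $n$ sides and a tree leading from the $n$ sides back to $e_0$. So each letter $\alpha$ gives a directed cycle through $e_0$. These $n$ cycles contain all turns and form a basis of the cycle space.

We use the following results of \cite[Sections 9 and 10]{FG}. Part (c) is the description of the monodromy used there to prove Theorem 9.3.

\begin{Theorem}[Fock--Goncharov]\label{FG}
Each triangulation gives $d-1$ coordinates per edge and $(d-1)(d-2)/2$ coordinates per triangle. They identify the space of conjugacy classes of framed tuples birationally with $\TT$. Forgetting the flags is a dominant and generically finite map to the space of conjugacy classes of tuples. Moreover:

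(a) Each coordinate is, up to sign, a Laurent monomial in determinants $A^{(i)}\wedge B^{(j)}\wedge C^{(l)}$, $i+j+l=d$, where $A,B,C$ are the flags at the vertices of a triangle. If all coordinates are positive, the flags of each triangle form a positive triple. For a positive triple all these determinants are nonzero.

(b) A flip of the triangulation changes the coordinates by a composition of cluster mutations. In particular it preserves $\Omega$ up to sign.

(c) For $z\in\TT$, each edge of $\mathcal T$ carries a projective basis in which the flags at its two ends are the standard flag and its opposite. The transition along a turn $t$ is a triangular matrix $M_t(z)$. Its entries are Laurent polynomials with nonnegative coefficients, and its diagonal entries are monomials. The tuple with coordinates $z$ is $g(z)$, where $g_\alpha(z)$ is the product of the $M_t(z)$ along the cycle $\alpha$.
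\end{Theorem}

We also use Lusztig's theorem \cite[Proposition 8.14]{Lu} in the following form: \emph{a limit of positive triples of flags is positive, provided that its three flags are pairwise transverse.}

\subsection{\textit{The invariant volume}}\label{volume}

A top step cuts off the triangle at the right vertex of the polygon and reglues it along its upper side. A bottom step reglues it along its lower side. This changes the fundamental polygon of the surface, and the side pairings change by the rules defining $\RR$. A triangulation containing the moved triangle is a triangulation of both polygons, and any two triangulations of a polygon are joined by flips. So by Theorem~\ref{FG}(b), every loop $\delta$ gives a birational map $\Phi_\delta$ of $\TT$ such that
\begin{equation}\label{Phi}
\Phi_\delta^*\Omega=\pm\Omega,\qquad g(\Phi_\delta z)\text{ is conjugate to }\RR_\delta g(z)\text{ in }\PGL(d,\C)^n .
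\end{equation}

Let $\mathcal X$ be the variety of conjugacy classes of irreducible tuples in $\PGL(d,\C)^n$ with trivial centralizer. It is smooth of dimension $D$, and the quotient map onto it is a submersion defined over $\R$. Choose a nonempty Zariski open set $\TT_0\subset\TT$ on which $z\mapsto[g(z)]$ is a local biholomorphism to $\mathcal X$.

If $\K=\C$, let $\Sigma=\TT_0$ and $\nu=|\Omega\wedge\overline\Omega|$.

If $\K=\R$, let $\Sigma$ be the set of $z\in\TT_0$ such that $g(z)$ is conjugate to a real tuple. The classes of real tuples form an open subset of $\mathcal X(\R)$. So $\Sigma$ is a semialgebraic, totally real, analytic submanifold of dimension $D$, and $\nu=|\Omega|$ is a positive smooth density on it. The coordinates of a point of $\Sigma$ need not be real.

In both cases proper complex subvarieties are $\nu$-null. For a Borel set $Z$ of complex tuples which is invariant under conjugation and scaling, put
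\[
\vol(Z)=\nu\{z\in\Sigma:\ g(z)\in Z\}.
\]
By \eqref{Phi}, and because the image of $\TT_0$ contains a Zariski open subset of $\mathcal X$, we have:

(V1) $\vol(\RR_\delta^{-1}Z)=\vol(Z)$ for every loop $\delta$.

(V2) $\vol(Z)=0$ if and only if $Z\cap\GL(d,\K)^n$ has Haar measure zero.

\subsection{\textit{Every direction at infinity creates a gap}}

For $v\in\R^D$ and a Laurent polynomial $f=\sum f_mz^m$, put
\[
|f|_v=\max\{e^{\langle m,v\rangle}:f_m\ne0\}.
\]
This is a non-archimedean absolute value. Extend it to an algebraic closure $\mathbb F$ of the field $\C(z)$, and regard $g(z)$ as a tuple over $\mathbb F$. By the dominance in Theorem~\ref{FG}, each $\RR_\delta g(z)$ is generic over $\mathbb F$. Write $a_\delta=(\RR_\delta g(z))_\omega$.

\begin{Theorem}\label{stretch}
For every $v\ne0$ there is a loop $\delta$ such that $a_\delta$ has two eigenvalues with different absolute values $|\cdot|_v$.
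\end{Theorem}

\begin{proof}
Suppose not. Then $|\tr a_\delta|_v^d\le|\det a_\delta|_v$ for all loops $\delta$.

Evaluate everything at the positive point $z=(e^{rv_1},\dots,e^{rv_D})$, where $r\to\infty$, and divide each $M_t$ by the positive $d$-th root of its determinant. The determinants are monomials, so $\tr a_\delta$ is now a bounded function of $r$ for each $\delta$. The $(i,j)$ entry of $M_t$ is comparable to $e^{rw_t(i,j)}$ for some $w_t(i,j)\in\R\cup\{-\infty\}$. Since $M_t$ is triangular with determinant one,
\begin{equation}\label{sum}
\sum_iw_t(i,i)=0 .
\end{equation}
The matrix $a_\delta$ is the product of the $M_t$ along a closed walk. Its trace is a sum of nonnegative terms, one for each closed sequence of indices along the walk. \emph{Each of these terms is therefore bounded.} We may rescale the basis vectors on the edges by positive factors, since this does not change the terms.

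\emph{Step 1: the diagonal entries.} Let $c_i(\alpha)$ be the sum of $w_t(i,i)$ over the cycle $\alpha$. Let $N_\delta$ be the column of index $\omega$ of $B_\delta$. The term with constant index $i$ gives $\langle c_i,N_\delta\rangle\le0$. By \eqref{sum} we have $\sum_ic_i=0$, so all these inequalities are equalities. By Lemma~\ref{dist}(b), $c_i=0$.

Thus $t\mapsto w_t(i,i)$ vanishes on the cycle space of the graph, and so is the coboundary of a function on its vertices. Rescaling the $i$-th basis vector of each edge by a suitable power of $e^r$, we arrange that
\[
w_t(i,i)=0\quad\text{for all }t\text{ and }i.
\]

\emph{Step 2: the other entries.} Put $w(i,j)=\max_tw_t(i,j)$. We claim that $\sum_{p=1}^lw(i_p,i_{p-1})\le0$ for every cycle of indices $i_0,\dots,i_l=i_0$. It suffices to consider $l\le d$. Choose turns $t_p$ with $w_{t_p}(i_p,i_{p-1})=w(i_p,i_{p-1})$, and take $\delta=\delta_*^{d+1}$. The word of $a_\delta$ is a concatenation of at least $d$ words of $\RR_{\delta_*}$, each containing every letter. Hence its walk passes through $t_1,\dots,t_l$ in this order. Consider the term of the trace in which the index changes from $i_{p-1}$ to $i_p$ at the chosen passage through $t_p$, and does not change elsewhere. By Step 1 its growth rate is the sum in question. The claim follows.

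Let $f(i)$ be the largest total weight of a path of indices ending at $i$, the empty path included. By the claim $f(i)$ is finite, and $w(i,j)+f(j)-f(i)\le0$. Conjugate all the $M_t$ by the same matrix $\operatorname{diag}(e^{rf(i)})$. Now all their entries are bounded, and their diagonal entries are bounded away from zero.

\emph{Step 3: the coordinates.} Along some sequence $r\to\infty$, all the $M_t$ converge to invertible matrices. The two turns of a triangle link the bases of its three edges. So its three flags converge in each of these bases. Any two of the flags sit at the ends of an edge, and in the basis of that edge they are the standard flag and its opposite. Hence they remain transverse in the limit. By Lusztig's theorem the limit triple is positive.

A coordinate involves the flags of one triangle, or of the two triangles adjacent to an edge. Compute it in the basis of an edge of that triangle, or of the common edge. By Theorem~\ref{FG}(a), it converges to a finite nonzero limit. But the coordinates are $e^{rv_1},\dots,e^{rv_D}$. So $v=0$, a contradiction.
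\end{proof}

\subsection{\textit{The finite volume theorem}}

For a finite set $S$ of loops, put
\[
W_S=\{g\in \GL(d,\C)^n:\ \RR_\delta g\text{ is not ping-pong for any }\delta\in S\}.
\]

\begin{Theorem}\label{finite}
For every $\varepsilon>0$ there is a finite set $S$ of loops with $\vol(W_S)<\varepsilon$.
\end{Theorem}

\begin{proof}
The sets $W_S$ decrease as $S$ grows. By Lemma~\ref{ae} and (V2), their intersection has volume zero. So it suffices to find one $S$ with $\vol(W_S)<\infty$.

For a loop $\delta$ and $1\le k<d$, let $\psi_{\delta,k}(v)$ be the number $\log\chi_k(\RR_\delta g(z))$ computed with the absolute value $|\cdot|_v$. The minors involved are Laurent polynomials. Hence $\psi_{\delta,k}$ is continuous, and positively homogeneous of degree one. By Theorem~\ref{stretch} and Lemma~\ref{twist}, for each $v\neq0$ some $\psi_{\delta,k}(v)$ is positive. By compactness of the unit sphere there are a finite set $S$ and $\eta>0$ such that
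\begin{equation}\label{trop}
\max_{\delta\in S,\ k}\psi_{\delta,k}(v)\ge5\eta|v|\qquad\text{for all }v\in\R^D .
\end{equation}

Let $\mathcal L$ be the finite set of nonzero Laurent polynomials which are minors of an entry, or of a product of two entries, of some $\RR_\delta g(z)$ with $\delta\in S$. Let $z\in\TT$ and $v=\Log z$. We always have $|f(z)|\le C|f|_v$ for $f\in\mathcal L$. Call $z$ \emph{regular} if also
\[
|f(z)|\ge e^{-\eta|v|}|f|_v\qquad\text{for all }f\in\mathcal L .
\]
Written as a minimum of fractions, $\chi_k$ has four factors $\|\cdot\|_k$ in each numerator. So at a regular point the complex tuple $g(z)$ satisfies
\[
\log\chi_k(\RR_\delta g(z))\ge\psi_{\delta,k}(v)-4\eta|v|-C\qquad(\delta\in S).
\]
By \eqref{trop} and Lemma~\ref{pp}, $g(z)\notin W_S$ if $z$ is regular and $|v|$ is large enough.

It remains to bound the measure of the other points. Cover $\TT$ by the boxes $Q_u=\{z:|\Log z-u|_\infty\le1\}$, $u\in\mathbb Z^D$. By Lemma~\ref{sublevel}, each $\Sigma\cap Q_u$ has finite measure, and its irregular points have measure at most $Ce^{-c|u|}$. This is summable over $u$.
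\end{proof}

\section{Typical simple cocycles are fully dominated}

\subsection{\textit{One gap}}\label{onegap}

\begin{Theorem}\label{one}
Let $d\ge2$ and let the permutation be irreducible. For almost every $\lambda$, almost every $g\in\GL(d,\K)^n$ is $k$-dominated over $T$ for some $k$.
\end{Theorem}

\begin{proof}
Almost every $\lambda$ reaches the standard permutation $\pi$ of its class. There are countably many initial paths leading to $\pi$, and each acts on lengths and on tuples by maps preserving null sets. So we may start at $\pi$.

Let $\mathbb P$ be normalized Lebesgue measure on the lengths. Let $\gamma_j=\gamma_j(\lambda)$ be the initial path of $\lambda$ up to the end of the $j$-th occurrence of $\delta_*$. It is a loop. By Lemma~\ref{dist}(b), the increasing $\sigma$-algebras $\mathcal F_j$ generated by $\gamma_j$ together generate all Borel sets, modulo null sets.

Let $Z$ be the Borel set of pairs $(\lambda,g)$ such that $g$ is not $k$-dominated for any $k$. Write $Z^g$ and $Z_\lambda$ for its sections. Fix a finite set $S$ of loops and a tuple $g$. Suppose that $\RR_{\gamma_j}g\notin W_S$. Then there is $\delta\in S$ such that every $\lambda$ whose path begins with $\gamma_j\delta$ lies outside $Z^g$. By Lemma~\ref{dist}(a),
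\[
\mathbb P(Z^g\mid\mathcal F_j)\le1-\min_{\delta\in S}p(\delta)\qquad\text{whenever }\RR_{\gamma_j}g\notin W_S .
\]
On the other hand, $\mathbb P(Z^g\mid\mathcal F_j)\to1$ almost everywhere on $Z^g$, by martingale convergence. So for almost every $\lambda\in Z^g$ we have $\RR_{\gamma_j}g\in W_S$ for all large $j$. By Fubini's theorem, Fatou's lemma and (V1),
\[
\int\vol(Z_\lambda)\,d\mathbb P\le\int\liminf_{j\to\infty}\vol\big(\RR_{\gamma_j(\lambda)}^{-1}W_S\big)\,d\mathbb P=\vol(W_S).
\]
By Theorem~\ref{finite} the left side is zero. Now apply (V2).
\end{proof}

\subsection{\textit{Reduction to diagonal blocks}}\label{blocks}

Let $b_1,\dots,b_{n-1}$ be the nonzero left endpoints of the intervals $I_\alpha$, and let $b'_1,\dots,b'_{n-1}$ be those of the intervals $TI_\alpha$. Keane's condition says that $T^mb\ne b_i$ for all $m\ge1$, all $i$, and every left endpoint $b$ of an $I_\alpha$. It implies that the backward orbits of the $b_i$ avoid $0$ and the $b'_l$, and that the forward orbits of the $b'_i$ avoid $0$ and the $b_l$.

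We recall the standard theory of dominated splittings \cite{BG,Ru}, applied to the subshift of itineraries of $T$. Let $g^0$ be $k$-dominated. Then all complex tuples $g$ near $g^0$ are $k$-dominated. They have an invariant splitting $\C^d=E(x)\oplus F(x)$, with $\dim E=k$ and angle bounded below, in which $E$ dominates $F$ at a uniform exponential rate. Up to an error $Ce^{-cm}$, the space $E(x)$ is determined by the letters of $T^{-1}x,\dots,T^{-m}x$, and $F(x)$ by the letters of $x,\dots,T^{m-1}x$. The splitting is holomorphic in $g$, and real when $g$ is real. The constants are uniform near $g^0$.

\begin{Theorem}\label{block}
Let $T$ satisfy Keane's condition and let $g^0\in\GL(d,\K)^n$ be $k$-dominated. On a neighbourhood of $g^0$ there is a real analytic submersion
\[
g\mapsto(g',g'')\in\GL(k,\K)^n\times\GL(d-k,\K)^n
\]
with the following property. For each $g$ there is $H:I\to\GL(d,\K)$, with $H^{\pm1}$ of bounded variation, such that
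\[
\phi_g(x)H(x)=H(Tx)\big(\phi_{g'}(x)\oplus\phi_{g''}(x)\big)\qquad\text{for all }x\in I.
\]
The first block corresponds to $E$ and the second to $F$.
\end{Theorem}

\begin{proof}
We work with complex $g$ near $g^0$. Every construction is real for real $g$, when $g^0$ is real.

Let $\mathcal J$ be the closure of the right continuous, matrix valued step functions on $I$, in the norm given by the supremum plus the variation. It is a Banach algebra, invariant under composition with $T$. Each of its elements equals its value at $0$ plus the sum of its jumps. In particular, \emph{an element of $\mathcal J$ is constant on any interval where it has no jumps.}

\emph{Step 1: the jumps of the splitting.} Let $\Pi(x)$ be the projection onto $E(x)$ along $F(x)$. The points $T^{-j}b_i$ and $T^jb'_i$, $0\le j<m$, cut $I$ into at most $2nm$ intervals. On each of them $\Pi$ oscillates by at most $Ce^{-cm}$. So $\Pi$ is the uniform limit of step functions $\Pi_m$ with $\|\Pi_{m+1}-\Pi_m\|_{\mathcal J}\le Cme^{-cm}$, and $\Pi\in\mathcal J$. Its jumps occur only at the points $T^{-j}b_i$ and $T^jb'_i$, $j\geq 0$, and have size at most $Ce^{-cj}$.

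By Keane's condition, all negative powers of $T$ are continuous at $T^{-j}b_i$, so $E$ does not jump there. In the same way $F$ does not jump at $T^jb'_i$. For $0<y<1$ put
\[
J_y=\Pi(y)\Pi(y-)+(1-\Pi(y))(1-\Pi(y-)).
\]
Then $J_y\Pi(y-)=\Pi(y)J_y$, and $\|J_y-1\|\le C\|\Pi(y)-\Pi(y-)\|$. Moreover $J_y$ is the identity on the subspace that does not jump, and on the quotient by that subspace. In particular it is invertible.

\emph{Step 2: the transfer function.} Choose a matrix $H_0$, as a local holomorphic function of $\Pi(0)$, such that $H_0^{-1}\Pi(0)H_0=1_k\oplus0$. Put
\[
H(x)=\Big(\prod_{0<y\le x}J_y\Big)H_0,
\]
with larger $y$ on the left. The product converges absolutely, locally uniformly in $g$, and $H^{\pm1}\in\mathcal J$. The function $H^{-1}\Pi H$ has no jumps, so it equals $1_k\oplus0$.

On $I_\alpha$ we have $\Pi(Tx)g_\alpha=g_\alpha\Pi(x)$. Hence $J_{Ty}g_\alpha=g_\alpha J_y$ for $y$ in the interior of $I_\alpha$. So $H(Tx)^{-1}g_\alpha H(x)$ has no jumps in $I_\alpha$, and it equals a constant matrix $\tilde g_\alpha$. This matrix commutes with $1_k\oplus0$, so $\tilde g_\alpha=g'_\alpha\oplus g''_\alpha$. It depends holomorphically on $g$.

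\emph{Step 3: the map is a submersion.} Put $K_y=H(y-)^{-1}H(y)$. By Step 1, $K_{b_i}$ is block upper unitriangular and $K_{b'_i}$ is block lower unitriangular. Consider the holomorphic map
\[
\Xi(g)=\big(\tilde g,\ (K_{b_i})_i,\ (K_{b'_i})_i,\ \Pi(0)\big).
\]
Its target has dimension
\[
n\big(k^2+(d-k)^2\big)+2(n-1)k(d-k)+2k(d-k)=nd^2,
\]
which is the dimension of its domain.

We claim that $\Xi$ is injective. For $y$ in the interior of $I_\alpha$ we have $K_{Ty}=\tilde g_\alpha K_y\tilde g_\alpha^{-1}$. The points $T^{-j}b_i$ with $j\ge1$ and $T^jb'_i$ with $j\ge0$ are all interior points. So $\Xi(g)$ determines every $K_y$, and it determines $H(0)=H_0$. If $H$ and $\hat H$ have the same such data, then $H\hat H^{-1}$ has no jumps and equals $1$ at $0$. Thus $\Xi(g)$ determines $H$, and hence $g_\alpha=H(Tx)\tilde g_\alpha H(x)^{-1}$.

An injective holomorphic map between manifolds of the same dimension has invertible derivative. At a real tuple this derivative is the complexification of the derivative of the real map. So for both fields $\Xi$ is a local diffeomorphism, and $g\mapsto\tilde g$ is a submersion.
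\end{proof}

In Theorem~\ref{block}, the singular values of $\phi_g^m(x)$ agree up to bounded factors with those of $\phi^m_{g'}(x)$ followed by those of $\phi^m_{g''}(x)$. Therefore
\begin{equation}\label{iff}
g\text{ is fully dominated}\iff g'\text{ and }g''\text{ are fully dominated},
\end{equation}
where the condition is empty for a block of size one.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\lambda$ satisfying Keane's condition and the conclusion of Theorem~\ref{one} for all $d\ge2$. Openness was recalled above. We prove the statement about measure for $\GL(d,\K)$ by induction on $d$, the case $d=1$ being empty.

Almost every $g$ is $k$-dominated for some $k$. The set of such $g$ is covered by countably many of the neighbourhoods in Theorem~\ref{block}. By induction, almost every pair $(g',g'')$ consists of fully dominated tuples. The preimage of a null set under a submersion is null, so \eqref{iff} completes the induction.

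Domination is unchanged when the entries are multiplied by scalars. So the statement for $\SL(d,\K)$ follows by Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{diag}]
Apply Theorem~\ref{block} repeatedly, using \eqref{iff}, until all blocks have size one.
\end{proof}

\section{Typical noncompact extensions are ergodic and not cohomologous}

\subsection{\textit{Proofs of the applications}}

\begin{proof}[Proof of Theorem~\ref{homog}]
Let $T$ be ergodic and $g$ fully dominated. Then $\phi_g^m(x)$ leaves every compact subset of $G$ as $m\to\infty$, uniformly in $x$. The Howe--Moore theorem \cite{HM} says that the matrix coefficients of $G$ on the functions of mean zero in $L^2(G/\Gamma)$ vanish at infinity. So for such functions $f_1,f_2$ and bounded functions $u_1,u_2$ on $I$,
\[
\langle(u_1f_1)\circ T_g^m,u_2f_2\rangle=\int_Iu_1(T^mx)\overline{u_2(x)}\,\big\langle f_1(\phi_g^m(x)\,\cdot),f_2\big\rangle\,dx\longrightarrow0 .
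\]
These products span a dense subspace of the orthogonal complement of the functions of $x$. Hence $T_g$ is mixing on that complement, and every eigenfunction of $T_g$ is an eigenfunction of $T$. So $T_g$ is ergodic. If $\pi$ is not a rotation, almost every $T$ is weakly mixing \cite{AF}, and then so is $T_g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cohom}]
Let $T$ be ergodic, satisfy Keane's condition, and satisfy Theorem~\ref{main}. By Theorem~\ref{diag} and Birkhoff's theorem, the Lyapunov exponents of a fully dominated $g$ are
\[
L_j(g)=\sum_\alpha\lambda_\alpha\log|(\tilde g_\alpha)_{jj}| .
\]
Since $g\mapsto\tilde g$ is locally a submersion, every level set of $L_1-L_2$ is null in $\GL(d,\K)^n$. The function $L_1-L_2$ is invariant under scaling, so the same holds in $\SL(d,\K)^n$.

Finally, suppose that $f(Tx)\phi_g(x)=\phi_h(x)f(x)$ almost everywhere, with $f$ measurable. By Poincar\'e recurrence, for almost every $x$ the matrices $f(T^mx)^{\pm1}$ are bounded along a subsequence. So $g$ and $h$ have the same exponents, and $g$ lies in one level set of $L_1-L_2$.
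\end{proof}

\subsection{Open problems}

\textbf{Problem 1.} Does Theorem~\ref{main} hold for every noncompact semisimple group, with domination for all simple restricted roots? The coordinates of \cite{FG} exist in all types. Lemma~\ref{ae} needs a new proof for groups in which the elliptic elements have interior.

\textbf{Problem 2.} For typical $\lambda$, does the set of tuples that are not fully dominated have less than full Hausdorff dimension?

\textbf{Problem 3.} Which individual tuples are fully dominated over almost every IET?

\section{Appendix.}

\subsection{A ping-pong criterion.}

\begin{Lemma}\label{pp}
There is a constant $C_d$ such that every tuple $h\in\GL(d,\C)^n$ with $\chi_k(h)\ge C_d$ is ping-pong.
\end{Lemma}

\begin{proof}
Let $N_\alpha$ be $\Lambda^kh_\alpha$ divided by its operator norm. Let $\kappa$ be the largest of the second singular values of the $N_\alpha$, and let $\epsilon=\min\|N_\alpha N_\beta\|\le1$. The number $\|M\|_j$ is comparable to $s_1(M)\cdots s_j(M)$, with constants depending only on $d$. So for large $C_d$ the hypothesis gives $\kappa\le\epsilon^2/100$.

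Write $N_\alpha=u_\alpha v_\alpha^*+E_\alpha$, with unit vectors $u_\alpha,v_\alpha$ and $\|E_\alpha\|\le\kappa$. Then $|v_\alpha^*u_\beta|\ge\epsilon-2\kappa$. If $|w|\le\epsilon/4$, it follows that
\[
N_\alpha(u_\beta+w)=\rho\,(u_\alpha+w'),\qquad|\rho|\ge\epsilon/2,\qquad|w'|\le4\kappa/\epsilon\le\epsilon/4 .
\]
Hence a product $N$ of $m$ of these matrices has $\|N\|\ge\frac34(\epsilon/2)^m$, while $\|\Lambda^2N\|\le\kappa^m$. For the corresponding product of entries of $h$ we obtain
\[
s_{k+1}/s_k=\|\Lambda^2N\|/\|N\|^2\le2\,(4\kappa/\epsilon^2)^m\le2\cdot25^{-m}.\qedhere
\]
\end{proof}

\subsection{Sublevel sets of Laurent polynomials.}

\begin{Lemma}\label{sublevel}
Let $\Sigma$ and $\nu$ be as in Section~\ref{volume}, and let $f$ be a nonzero Laurent polynomial. There are $C,c>0$ such that for all $u\in\R^D$ and $s>0$,
\[
\nu(\Sigma\cap Q_u)\le C,\qquad\nu\{z\in\Sigma\cap Q_u:\ |f(z)|\le s|f|_u\}\le Cs^c .
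\]
\end{Lemma}

\begin{proof}
The substitution $z_i=e^{u_i}y_i$ preserves $\Omega$. It takes $Q_u$ to $Q_0$, and $\Sigma$ to a set $\Sigma_u$ belonging to one fixed semialgebraic family. Put $\theta=\dim_\R\K$. On $\Sigma_u\cap Q_0$ the measure is comparable to $|dy_1\wedge\dots\wedge dy_D|^\theta$.

For polynomials $p_1,\dots,p_D$ of bounded degree and a Borel set $Y\subset\Sigma_u$, we have
\begin{equation}\label{area}
\int_Y|dp_1\wedge\dots\wedge dp_D|^\theta\le C\prod_i\sup_Y|p_i|^\theta .
\end{equation}
For $\K=\C$ this follows from the area formula and B\'ezout's theorem. For $\K=\R$, expand the form into $2^D$ terms, in each of which every $p_i$ is replaced by its real or imaginary part. Apply the area formula to each resulting map $\Sigma_u\to\R^D$. The number of isolated points in a fibre is bounded throughout a semialgebraic family, and \eqref{area} follows.

Taking $p_i=y_i$ gives the first estimate of the lemma. Replacing one $y_l$ by a polynomial $q$ of bounded degree gives, for $0<\sigma<1$,
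\begin{equation}\label{step}
\nu\{y\in\Sigma_u\cap Q_0:\ |q|\le\sigma^2,\ |\partial_lq|>\sigma\}\le C\sigma .
\end{equation}

Multiply $f(z)/|f|_u$ by a fixed monomial in $y$ to obtain a polynomial $p(y)$. Its degree $m$ does not depend on $u$, and its largest coefficient is bounded below. So at each point of $Q_0$ some partial derivative of $p$, of order at most $m$, has modulus at least $c_0$, where $c_0>0$ is independent of $u$. It suffices to estimate the set $\{|p|\le s\}$ for small $s$.

Put $\sigma_j=s^{2^{-j}}$, and let $s$ be so small that $\sigma_m<c_0$. Let $|p(y)|\le s=\sigma_0$. Follow a chain of successive partial derivatives from $p$ to one whose modulus at $y$ is at least $c_0$. At some stage we meet a derivative $q$ of order $j<m$ with $|q(y)|\le\sigma_j=\sigma_{j+1}^2$ and $|\partial_lq(y)|>\sigma_{j+1}$. There are boundedly many choices of $q$ and $l$. By \eqref{step}, the total measure is at most $C\sigma_m$.
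\end{proof}

\end{document}
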